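\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\ba{\mathbf{a}}
\def\cS{\mathcal{S}}
\def\cP{\mathcal{P}}
\def\cA{\mathcal{A}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\F{\mathbb{F}}
\def\Vol{\mathit{Vol}}
\def\eps{\epsilon}

\begin{document}

\title{Improved Constructions of Progression-Free Sets\\ for All Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The construction of Behrend, later refined by Elkin, gives a dense subset of
$\{1,2,\ldots,n\}$ in which no element is the average of two others. It applies
to every weighted average $a_1x_1+\cdots+a_kx_k=qy$, where $q=\sum a_i$, and its
density is about $2^{-2\sqrt{2\log_2 q\,\log_2 n}}$. This deteriorates as the
weights grow, and loses a power of $n$ when $q$ is a power of $n$.

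We remove the dependence on the weights: for all positive weights and all $n$
there is such a set $S$ with
$$|S| ~\ge~ n\cdot 2^{-c_k(\log_2 n)^{k/(k+1)}},$$
where $c_k$ depends only on $k$. For two coprime weights with
$\log_2 q\ge\sqrt{\log_2 n}$ the exponent drops to $1/2$. For every fixed choice
of weights we also lower the constant in the exponent of Behrend's bound.
Finally, for almost all large weights of arbitrary signs we obtain sets of size
$n^{1-\eps}$. All the proofs are elementary.
\end{abstract}

\section{Introduction}

A \emph{weight vector} is a tuple $\ba=(a_1,\ldots,a_k)$ of $k\ge2$ positive
integers with greatest common divisor $1$. Put $q=a_1+\cdots+a_k$. A set $S$ is
\emph{$\ba$-progression-free} if every solution in $S$ of
\begin{equation}\label{eq:main}
a_1x_1+\cdots+a_kx_k ~=~ q\,y
\end{equation}
has $x_1=\cdots=x_k=y$. We write $\nu_\ba(n)$ for the maximum size of such a set
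$S\subseteq\{1,\ldots,n\}$. Ordinary progression-free sets correspond to
$\ba=(1,1)$, and in that case we write $\nu(n)$.

The study of $\nu(n)$ goes back to Erd\H{o}s and Tur\'an \cite{ET36}. Salem and
Spencer \cite{SS42} proved that $\nu(n)=n^{1-o(1)}$, and Behrend \cite{B46} proved
\begin{equation}\label{eq:shape}
\nu(n) ~\ge~ n\cdot2^{-(C+o(1))\sqrt{\log n}}
\end{equation}
with $C=2\sqrt2$. Elkin \cite{E11} gained a factor of order $\sqrt{\log n}$ over
Behrend, obtaining $\nu(n)=\Omega(n\,2^{-2\sqrt2\sqrt{\log n}}\log^{1/4}n)$.
Green and Wolf \cite{GW10} reproved this by working in a torus. The constant was
lowered to $C<2.667$ by Elsholtz, Hunter, Proske and Sauermann \cite{EHPS24},
and to $C<2.607$ by Elsholtz and Roth \cite{ER26}. For upper bounds see Roth
\cite{R53}, Kelley and Meka \cite{KM23}, and Raghavan \cite{Ra26}.

Behrend's argument works for any weights (see Ruzsa \cite{Ru93} and
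Section~\ref{sec:behrend}). For fixed $\ba$ it gives
\begin{equation}\label{eq:behrend}
\nu_\ba(n) ~\ge~ n\cdot2^{-(2\sqrt{2\log q}+o(1))\sqrt{\log n}}.
\end{equation}
The argument pays a factor of $q$ for each digit, so it yields sets of size
$n^{1-o(1)}$ only when $q=n^{o(1)}$. Our main result removes this restriction.

\begin{theorem}\label{thm:uniform}
For every $k\ge2$ there is a constant $c_k$ such that, for every weight vector
$\ba$ of length $k$ and every $n\ge2$,
$$\nu_\ba(n) ~\ge~ n\cdot2^{-c_k(\log n)^{k/(k+1)}}.$$
\end{theorem}

We know of no earlier bound $n^{1-o(1)}$ that is uniform in the weights, even
for $k=2$. For two large weights we recover the shape (\ref{eq:shape}), with a
constant that does not depend on them.

\begin{theorem}\label{thm:two}
There is a universal constant $c$ such that, for every weight vector
$\ba=(a_1,a_2)$ and every $n\ge2$,
$$\nu_\ba(n) ~\ge~ n\cdot2^{-c\left(\sqrt{\log n}+\log n/\log q\right)}.$$
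\end{theorem}

At the other end of the range, we show that the constant in (\ref{eq:behrend})
is not optimal for any fixed weights. To our knowledge this was known only for
$\ba=(1,1)$.

\begin{theorem}\label{thm:fixed}
Fix a weight vector $\ba$. Put $\rho=(\min_i a_i)/q$ and $\mu=\rho/(1+\rho)$, and
let $\theta$ be the larger root of
\begin{equation}\label{eq:theta}
\theta^2-\Bigl(1+\mu-\frac25\rho^2\Bigr)\theta+\frac58\rho\mu ~=~ 0.
\end{equation}
Then $\theta>1+\rho/4$, and
$$\nu_\ba(n) ~\ge~ n\cdot2^{-(2\sqrt{2\log(q/\theta)}+o(1))\sqrt{\log n}}.$$
\end{theorem}

For $x_1+2x_2=3y$ and for $x_1+x_2+x_3=3y$ the constant falls from
$3.560\ldots$ to $3.310\ldots$. For $x_1+x_2=2y$ it is $2.542\ldots$, so
Theorem~\ref{thm:fixed} also improves the bounds on $\nu(n)$ in
\cite{E11,EHPS24,ER26}.

Behrend's argument needs the weights to be positive. The definition of
$\nu_\ba(n)$, however, makes sense for every $\ba\in\Z^k$, and the order of
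magnitude in this generality is a problem raised by Ruzsa \cite{Ru93}. Our method
dispenses with positivity for almost all large weights.

\begin{theorem}\label{thm:signs}
Fix $k\ge2$, and let $Q$ be a large integer. There is
$\eps=O_k((\log Q)^{-1/k})$ such that all but an $O(Q^{-1/2})$-fraction of the
vectors $\ba\in\{-Q,\ldots,Q\}^k$ satisfy $\nu_\ba(n)\ge n^{1-\eps}$ for all
sufficiently large $n$.
\end{theorem}

To prove Theorems~\ref{thm:uniform}, \ref{thm:two} and \ref{thm:signs} we change
the set of digits. Behrend's digits form an interval, which equation
(\ref{eq:main}) expands by a factor of about $q$. Our digits are the values of
integer polynomials at the point $(a_1/q,\ldots,a_{k-1}/q)$. At a suitable scale
this set expands little, whatever algebraic relations the weights satisfy.
(Expansions in a base adapted to the coefficients were used for particular
equations in \cite{Ru93}.)

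Theorem~\ref{thm:fixed} is proved in a torus, with the embedding of \cite{GW10}
and a potential function as in \cite{EHPS24}. From \cite{EHPS24} we also take the
idea of letting one coordinate wrap around while another is rescaled, and from
\cite{ER26} the idea of passing a wrap-around on from each coordinate to the next.
In our construction all the later coordinates are rescaled at once, by factors
determined by the weights.

\section{Preliminaries}\label{sec:prel}

Logarithms are to base $2$, and $L=\log n$ throughout. The norm $\|\cdot\|$ is
Euclidean. A subscript in $O_k(\cdot)$ allows the implied constant to depend on
$k$. We apply the term $\ba$-progression-free to sets of vectors as well. In all
the theorems we may assume that $n$ is large, since $\nu_\ba(n)\ge1$.

If real vectors satisfy $\sum_i a_iv_i=qw$, then
\begin{equation}\label{eq:convex}
\sum_i a_i\|v_i\|^2-q\|w\|^2 ~=~ \sum_i a_i\|v_i-w\|^2 .
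\end{equation}
Hence, for positive weights, every sphere centered at the origin is
$\ba$-progression-free.

\begin{lemma}\label{lm:average}
If $N\ge n$ and $S\subseteq\{0,\ldots,N-1\}$ is $\ba$-progression-free, then
$\nu_\ba(n)\ge n|S|/(2N)$.
\end{lemma}
\begin{proof}
Cover $\{0,\ldots,N-1\}$ by $\lceil N/n\rceil\le2N/n$ intervals of $n$ integers,
and translate the one that contains most elements of $S$. Equation
(\ref{eq:main}) is invariant under translation.
\end{proof}

We use two estimates of Chebyshev. For an integer $X\ge2$, the product of the
primes up to $X$ is $2^{\Theta(X)}$, and
$\operatorname{lcm}(1,\ldots,X)=2^{O(X)}$. We also use the Schwartz--Zippel
lemma: a non-zero polynomial of total degree $d$ in $k$ variables vanishes on at
most a $d/|A|$-fraction of a finite grid $A^k$.

\section{Behrend Construction}\label{sec:behrend}

We recall the proof of (\ref{eq:behrend}), in order to locate the loss. The
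squared norm takes at most $hm^2$ values on $\{0,\ldots,m-1\}^h$, so some sphere
contains a set $\cS$ of at least $m^{h-2}/h$ of these vectors. Read each vector
of $\cS$ as the digits of an integer in base $qm$.

Suppose that the integers obtained from $v_1,\ldots,v_k,w\in\cS$ satisfy
(\ref{eq:main}). If $\sum_i a_iv_i-qw$ were non-zero, its lowest non-zero entry
would be divisible by $qm$. All its entries are smaller than $qm$ in absolute
value, so it is zero, and (\ref{eq:convex}) gives $v_1=\cdots=v_k=w$. Take
$h=\lceil\sqrt{2L/\log q}\,\rceil$ and $m=\lceil n^{1/h}\rceil$. By
Lemma~\ref{lm:average} with $N=(qm)^h$,
$$\nu_\ba(n) ~\ge~ \frac{n}{2hm^2q^h} ~\ge~ \frac{n}{8hq}\cdot2^{-2\sqrt{2L\log q}}.$$

The weights enter only through the factor $q^h$, which is the price of avoiding
carries. Section~\ref{sec:our} replaces it by a price that is independent of the
weights. Section~\ref{sec:fixed} reduces it to about $(q/\theta)^h$.

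\section{Our Construction}\label{sec:our}

In this section we prove Theorems~\ref{thm:uniform}, \ref{thm:two} and
\ref{thm:signs}. Put $t_i=a_i/q$, so that $t_1+\cdots+t_k=1$. For a finite
non-empty set $F\subseteq\Q$ of ``digits'', let
$$G(F) ~=~ \{t_1f_1+\cdots+t_kf_k-f \;:\; f_1,\ldots,f_k,f\in F\}.$$
Taking $f_1=\cdots=f_k$ shows that $G(F)$ contains $F-F$, and in particular $0$.

The following lemma takes the place of the expansion in base $qm$. It is an
instance of the standard technique of projecting by a random linear form modulo a
prime. It holds for weights of any signs, provided that $q\neq0$.

\begin{lemma}\label{lm:transfer}
Suppose that $q^eF\subseteq\Z$ for an integer $e\ge0$. Let $\beta\ge1$ satisfy
$|q|\le2^\beta$ and $|q^{e+1}g|\le2^\beta$ for all $g\in G(F)$. If
$\cS\subseteq F^h$ is $\ba$-progression-free and $N\ge\max\{n,|G(F)|^h\}$, then
$$\nu_\ba(n) ~=~ \Omega\Bigl(n\cdot\frac{|\cS|}{\beta N}\Bigr),$$
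with a universal implied constant.
\end{lemma}
\begin{proof}
Write $G=G(F)$. The non-zero integer $q\prod_{g\in G\setminus\{0\}}(q^{e+1}g)$
has absolute value at most $2^{\beta|G|}\le2^{\beta N}$. By Chebyshev's estimate,
for a universal constant $c'$ the product of the primes in $(N,c'\beta N]$ is
larger than this. So some prime $p$ in this range does not divide that integer.
Reduction modulo $p$ is then a ring homomorphism $\Z[1/q]\to\F_p$, and it sends no
non-zero element of $G$ to zero.

Choose $\lambda\in\F_p^h$ uniformly at random, and put
$\hat v=\sum_l\lambda_lv_l\in\F_p$ for $v\in\Z[1/q]^h$. A non-zero $v\in G^h$ has
$\hat v=0$ with probability $1/p$. Since $|G|^h<p$, we can fix $\lambda$ so that
this happens for no non-zero $v\in G^h$.

As $F-F\subseteq G$, the map $v\mapsto\hat v$ is one-to-one on $\cS$. If the
images of $v_1,\ldots,v_k,w\in\cS$ satisfy (\ref{eq:main}) modulo $p$, then the
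vector $\sum_it_iv_i-w\in G^h$ is mapped to zero. Hence it is zero, and
$v_1=\cdots=v_k=w$. Thus the image of $\cS$, viewed as a subset of
$\{0,\ldots,p-1\}$, is $\ba$-progression-free. Apply Lemma~\ref{lm:average}.
\end{proof}

The parameter $\beta$ will grow like $\log q$. The next lemma keeps it small.

\begin{lemma}\label{lm:reduce}
For every weight vector $\ba$ and every $n$ there is a weight vector $\ba'$ of
the same length, with entries at most $k!\,n^k$, such that
$\nu_\ba(n)\ge\nu_{\ba'}(n)$.
\end{lemma}
\begin{proof}
Let $D$ be the set of $d\in\{-n,\ldots,n\}^k$ with $\langle\ba,d\rangle=0$. The
polyhedron
$$\{v\in\R^k : v_i\ge1\text{ for all }i,\ \ \langle v,d\rangle=0\text{ for all }d\in D\}$$
contains $\ba$ and contains no line, so it has a vertex. The vertex solves a
non-singular $k\times k$ linear system whose coefficients and right-hand sides
are integers of absolute value at most $n$. By Cramer's rule, a positive multiple
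of it is a weight vector $\ba'$ with entries at most $k!\,n^k$.

If $x_1,\ldots,x_k,y\in\{1,\ldots,n\}$ satisfy (\ref{eq:main}), then
$(x_i-y)_{i\le k}\in D$. So they also satisfy the equation with weights $\ba'$.
Hence every $\ba'$-progression-free subset of $\{1,\ldots,n\}$ is
$\ba$-progression-free.
\end{proof}

We now define the digits. Put $B=2k+1$. For $j\ge1$, let $\cP_j$ be the set of
polynomials in $\Z[s_1,\ldots,s_{k-1}]$ that have degree less than $j$ in each
variable, and coefficients of absolute value at most $(B^j-1)/2$. There are
$j^{k-1}$ monomials and $B^j$ choices for each coefficient, so
$|\cP_j|=B^{j^k}$. Let
$$t=(t_1,\ldots,t_{k-1}),\qquad F_j ~=~ \{P(t) : P\in\cP_j\}.$$
Different polynomials may give the same digit, and we make no attempt to
determine when they do.

Write $s_k=1-s_1-\cdots-s_{k-1}$. For $P_1,\ldots,P_k,P\in\cP_j$,
\begin{equation}\label{eq:step}
\sum_{i=1}^ks_iP_i-P ~=~ \sum_{i=1}^{k-1}s_i(P_i-P_k)+(P_k-P) ~\in~ \cP_{j+1},
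\end{equation}
because the degree in each variable rises by at most one, and the bound on the
coefficients is multiplied by at most $2k<B$. Consequently
$G(F_j)\subseteq F_{j+1}$.

\begin{lemma}\label{lm:scale}
For every $r\ge1$ there is an index $j$ with $r\le j<2r$ and
$|F_j|\ge|F_{j+1}|^{1-k/r}$.
\end{lemma}
\begin{proof}
An integer of absolute value at most $(B^{2r}-1)/2$ can be written as
$b_0+B^rb_1$ with integers $|b_0|,|b_1|\le(B^r-1)/2$. An exponent below $2r$ is
either below $r$, or $r$ plus a number below $r$. Hence every $P\in\cP_{2r}$ has
the form
$$P ~=~ \sum_{\omega\in\{0,1\}^k}
 s_1^{r\omega_1}\cdots s_{k-1}^{r\omega_{k-1}}B^{r\omega_k}P_\omega,
 \qquad P_\omega\in\cP_r .$$
The number $P(t)$ is determined by the $2^k$ numbers $P_\omega(t)$, so
$\log|F_{2r}|\le2^k\log|F_r|$. Also $|F_r|\ge B>1$. Therefore one of the $r$
ratios $\log|F_j|/\log|F_{j+1}|$, $r\le j<2r$, is at least $2^{-k/r}\ge1-k/r$.
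\end{proof}

It remains to count the possible squared norms. If $P_1,\ldots,P_h\in\cP_j$, then
$\sum_lP_l^2$ has degree less than $2j$ in each variable, and its coefficients
have absolute value at most $hj^{k-1}B^{2j}$. So the number of polynomials of
this form is at most
\begin{equation}\label{eq:norms}
V(j,h) ~=~ \bigl(3hj^{k-1}B^{2j}\bigr)^{(2j)^{k-1}}.
\end{equation}
In particular, the squared norm takes at most $V(j,h)$ values on $F_j^h$,
whatever the weights are.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
By Lemma~\ref{lm:reduce} we may assume that $\log q=O_k(L)$. Put
$r=\lceil L^{1/(k+1)}\rceil$, take $j$ from Lemma~\ref{lm:scale}, and set
$$h=\bigl\lceil L/\log|F_{j+1}|\bigr\rceil,\qquad N=|F_{j+1}|^h .$$
Then $N\ge\max\{n,|G(F_j)|^h\}$, and $\log N\le L+(2r)^k\log B=O_k(L)$. Since
$\log h=O(\log L)=O_k(r)$, formula (\ref{eq:norms}) gives
$\log V(j,h)=O_k(r^k)$.

Let $\cS$ be a largest subset of $F_j^h$ on which the norm is constant. By
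(\ref{eq:convex}) it is $\ba$-progression-free, and
$$\frac{|\cS|}{N} ~\ge~ \frac{N^{-k/r}}{V(j,h)} ~=~ 2^{-O_k(L/r+r^k)}
 ~=~ 2^{-O_k(L^{k/(k+1)})}.$$
As $0<t_i<1$, the elements of $F_{j+1}$ have absolute value $2^{O_k(r)}$. So
Lemma~\ref{lm:transfer} applies with $e=(k-1)(j-1)$ and $\beta=O_k(rL)$, and the
theorem follows.
\end{proof}

For two large weights, distinct polynomials give distinct digits. It is then
enough to fix two integrals of $\sum_lP_l^2$, which is much cheaper than fixing
all its coefficients.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Equation (\ref{eq:main}) reads $a_1(x_1-x_2)=q(y-x_2)$, and $a_1$ is coprime to
$q$. So $q$ divides $x_1-x_2$, and $\nu_\ba(n)=n$ if $q\ge n$. Assume that $q<n$,
and put
$$r=\lceil\sqrt L\,\rceil,\quad m=\min\{\lfloor q/2\rfloor,2^r\},\quad
h=\Bigl\lceil\frac{L}{(r+1)\log(4m)}\Bigr\rceil,\quad N=(4m)^{(r+1)h}.$$
Since $4m\ge\min\{q,2^r\}$, we have $rh=O(\sqrt L+L/\log q)$.

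Let $\cP$ be the set of polynomials in one variable $s$, of degree less than $r$,
with coefficients in $\{0,\ldots,m-1\}$. Let $F=\{P(t_1):P\in\cP\}$. For
$P_1,P_2,P\in\cP$, the polynomial
$$R ~=~ sP_1+(1-s)P_2-P ~=~ s(P_1-P_2)+(P_2-P)$$
has degree at most $r$, and coefficients of absolute value at most $2m-2<q$.
Hence $|G(F)|\le(4m)^{r+1}$, and $N\ge\max\{n,|G(F)|^h\}$. A non-zero integer
polynomial that vanishes at the reduced fraction $t_1=a_1/q$ has leading
coefficient divisible by $q$. So $R(t_1)=0$ only if $R=0$. In particular,
evaluation at $t_1$ is one-to-one on $\cP$.

For $X\in\cP^h$ define
$$I_1(X)=\int_0^1s\,\|X(s)\|^2\,ds,\qquad I_2(X)=\int_0^1(1-s)\,\|X(s)\|^2\,ds .$$
Both numbers lie in $[0,hr^2m^2)$, and both are integer multiples of
$1/\operatorname{lcm}(1,\ldots,2r)$. Hence they are both constant on a set of at
least $m^{rh}\,2^{-O(r+\log h)}$ tuples $X$. Let $\cS\subseteq F^h$ consist of
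the values at $t_1$ of these tuples.

Suppose that the values of three such tuples $X_1,X_2,Y$ satisfy (\ref{eq:main}).
Then $sX_1+(1-s)X_2=Y$ identically, and therefore
$$s\|X_1(s)\|^2+(1-s)\|X_2(s)\|^2-\|Y(s)\|^2 ~=~ s(1-s)\|X_1(s)-X_2(s)\|^2 .$$
The integral of the left-hand side over $[0,1]$ is
$I_1(X_1)+I_2(X_2)-I_1(Y)-I_2(Y)=0$. So $X_1=X_2=Y$, and $\cS$ is
$\ba$-progression-free. Finally,
$$|\cS|/N ~\ge~ 4^{-(r+1)h}\,m^{-h}\,2^{-O(r+\log h)} ~=~ 2^{-O(rh)},$$
and Lemma~\ref{lm:transfer} applies with $e=r-1$ and $\beta=O(rL)$.
\end{proof}

In this proof convexity was used at all points $s\in(0,1)$, and it did not matter
that $t_1$ is one of them. The same observation handles weights of both signs.

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
Let $r$ be the largest integer with $krB^{(r+1)^k}\le\sqrt Q$, so that
$r=\Omega_k((\log Q)^{1/k})$. Call $\ba$ \emph{generic} if $q\ne0$ and
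$P(t)\ne0$ for every non-zero $P\in\cP_{r+1}$. For each such $P$, the expression
$q^{(k-1)r}P(t)$ is a non-zero polynomial in $a_1,\ldots,a_k$ of degree at most
$kr$. By the Schwartz--Zippel lemma, at most a $(1+\sqrt Q)/(2Q+1)$-fraction of
the vectors $\ba$ are not generic.

Fix a generic $\ba$, and let $n\to\infty$. Put
$h=\lceil L/\log|\cP_{r+1}|\rceil$ and $N=|\cP_{r+1}|^h$, so that $N=\Theta(n)$.
Take a largest set of tuples $X\in\cP_r^h$ that share the same polynomial
$\|X(s)\|^2$, and let $\cS\subseteq F_r^h$ be the set of their values at $t$.

Suppose that the values of such tuples $X_1,\ldots,X_k,Y$ satisfy
(\ref{eq:main}). By (\ref{eq:step}) and genericity, $\sum_is_iX_i=Y$ identically.
On the non-empty open set where $s_1,\ldots,s_k>0$, identity (\ref{eq:convex})
with the weights $s_i$ gives $X_i(s)=Y(s)$ for all $i$. Hence $X_i=Y$ as
polynomials, and $\cS$ is $\ba$-progression-free.

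Evaluation at $t$ is one-to-one on $\cP_r$, again by genericity. Thus
$$|\cS| ~\ge~ \frac{N^{(r/(r+1))^k}}{V(r,h)} ~\ge~ \frac{N^{1-k/(r+1)}}{h^{O(1)}} .$$
Lemma~\ref{lm:transfer} applies with $\beta$ independent of $n$, and gives
$\nu_\ba(n)\ge n^{1-k/r}$ for large $n$.
\end{proof}

\section{Fixed Weights}\label{sec:fixed}

In this section we prove Theorem~\ref{thm:fixed}, apart from a volume estimate
that is deferred to Section~\ref{sec:volume}. Put $a=\min_ia_i$. Then
$\rho=a/q\le1/2$ and $\mu=a/(q+a)\le1/3$. We work in the circle $\T=\R/q\Z$, and
$\Vol$ denotes the uniform probability measure on a power of $\T$.

Fix an integer $h\ge2$. A point $x=(x_1,\ldots,x_h)\in\T^h$ has
\emph{multipliers} $M_j=M_j(x)\in\Z$ and \emph{digits} $u_j=u_j(x)\in[0,q)$,
defined in turn by
$$M_1=1,\qquad u_j\equiv M_jx_j+\mu\pmod q,\qquad
M_{j+1}=\begin{cases}aM_j&\text{if }u_j<1,\\-qM_j&\text{if }u_j\ge1.\end{cases}$$
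The multiplier $M_j$ is non-zero and depends only on $x_1,\ldots,x_{j-1}$. So the
digits of a uniformly random point are independent and uniform on $[0,q)$.

Fix $0<\eta<\rho$. A digit is \emph{low} if it lies in $[0,1)$, and \emph{high}
if it lies in $[1+\eta,1+\rho)$. Behrend's construction corresponds to allowing
low digits only. Define
$$\varphi(u)=\begin{cases}u&\text{if }0\le u<1,\\
1-(u-1)/\rho&\text{if }1\le u<1+\rho,\end{cases}
\qquad\quad b(p)=1+\frac54(p-\mu).$$
The \emph{block} $T\subseteq\T^h$ consists of the points for which every digit is
low or high, and
\begin{equation}\label{eq:block}
u_{j+1}<b(\varphi(u_j))\quad(1\le j<h),\qquad\quad u_h<\mu .
\end{equation}
In Section~\ref{sec:volume} we show that $1+\rho/4<\theta<1+\rho$, and that for
all sufficiently small $\eta$ (in terms of $\ba$ and $h$),
\begin{equation}\label{eq:vol}
\Vol(T) ~\ge~ \frac{\mu\,\theta^{h-1}}{2q^h}.
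\end{equation}

For the next two lemmas, let $x^{(1)},\ldots,x^{(k)},y\in T$ satisfy
$\sum_ia_ix^{(i)}=qy$ in $\T^h$. Write $u_{ij}=u_j(x^{(i)})$ and $v_j=u_j(y)$. If
the $k+1$ points have the same multiplier $M_j$, then
\begin{equation}\label{eq:carry}
\sum_ia_iu_{ij}-qv_j ~=~ q\kappa_j
\end{equation}
for an integer $\kappa_j$, which we call the \emph{carry}.

\begin{lemma}\label{lm:carry}
If the $k+1$ points have the same multiplier $M_j$, then $\kappa_j\ge0$.
\end{lemma}
\begin{proof}
Suppose not. As $v_j<2$, we have $\kappa_j=-1$, that is,
$\sum_ia_iu_{ij}=q(v_j-1)$. This quantity lies in $[0,q\rho)=[0,a)$. So $v_j$ is
high and all the $u_{ij}$ are low. We claim that for every $l$ with $j\le l\le h$,
\begin{equation}\label{eq:forced}
\sum_ia_i\varphi(u_{il})+a\varphi(v_l) ~=~ a,
\end{equation}
and that there is an integer $M$ with $M_{l+1}(y)=-qM$ and $M_{l+1}(x^{(i)})=aM$
for all $i$.

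For $l=j$ take $M=M_j$, and note that $a\varphi(v_j)=a-q(v_j-1)$. Assume the claim
for some $l<h$, and put $\Sigma=\sum_ia_iu_{i,l+1}+av_{l+1}$. By the definition of
the digits,
$$\Sigma ~\equiv~ aM\Bigl(\sum_ia_ix^{(i)}_{l+1}-qy_{l+1}\Bigr)+(q+a)\mu
 ~\equiv~ a \pmod q .$$
By (\ref{eq:block}) and (\ref{eq:forced}),
$$0 ~\le~ \Sigma ~<~ (q+a)+\frac54\bigl(a-(q+a)\mu\bigr) ~=~ q+a .$$
Since $a<q$, it follows that $\Sigma=a$. Each digit occurs in $\Sigma$ with a
weight of at least $a$. So each of them is at most $1$, and is therefore low. This
gives (\ref{eq:forced}) for $l+1$, and the statement about the multipliers holds
with $aM$ in place of $M$. The claim follows.

For $l=h$ all the digits are below $\mu$. The left-hand side of (\ref{eq:forced})
is then smaller than $(q+a)\mu=a$, a contradiction.
\end{proof}

Because the carries have only one sign, a suitably weighted norm is still convex.
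Put
$$K=1+6q/\eta^2,\qquad \Phi(x)=\sum_{j=1}^hK^{h-j}u_j(x)^2,\qquad
\Delta=\sum_ia_i\Phi(x^{(i)})-q\Phi(y).$$
For $\delta>0$, let $E_\delta$ be the set of $z\in\T^h$ with the following
property: for each $j$ there is a possible value $M$ of the multiplier $M_j$ such
that $Mz_j$ is within distance $\delta$ of zero in $\T$. The multiplier $M_j$ has
at most $h$ possible values. Hence
$\Vol(E_\delta)\le(2h\delta/q)^h\le(h\delta)^h$. Also $E_\delta=-E_\delta$.

\begin{lemma}\label{lm:potential}
We have $\Delta\ge0$. If $\Delta<\delta^2\le\eta^2/2$, then
$x^{(i)}-y\in E_\delta$ for every $i$.
\end{lemma}
\begin{proof}
Write $\Delta=\sum_jK^{h-j}\Delta_j$, where $\Delta_j=\sum_ia_iu_{ij}^2-qv_j^2$.
All digits are below $3/2$, so $\Delta_j\ge-3q$. Call an index $j$ \emph{regular}
if the $k+1$ points have the same multiplier $M_j$, the carry $\kappa_j$ is zero,
and their $j$th digits are all low or all high. Whenever $\kappa_j=0$, identity
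(\ref{eq:convex}) gives
\begin{equation}\label{eq:deltaj}
\Delta_j ~=~ \sum_ia_i(u_{ij}-v_j)^2 .
\end{equation}

Suppose that some index is not regular, and let $j$ be the first one. The
multipliers $M_j$ agree, so $\kappa_j\ge0$ by Lemma~\ref{lm:carry}. If
$\kappa_j\ge1$, then (\ref{eq:carry}) and convexity give
$\Delta_j\ge q(v_j+1)^2-qv_j^2\ge q$. If $\kappa_j=0$, then for some $i$ one of
$u_{ij},v_j$ is low and the other is high, and (\ref{eq:deltaj}) gives
$\Delta_j\ge\eta^2$. The earlier indices contribute non-negative terms. So in both
cases
$$\Delta ~\ge~ K^{h-j}\Bigl(\eta^2-\frac{3q}{K-1}\Bigr) ~\ge~ \frac{\eta^2}2 .$$

If every index is regular, then $\Delta\ge\sum_{i,j}(u_{ij}-v_j)^2$ by
(\ref{eq:deltaj}). Moreover $u_{ij}-v_j\equiv M_j(x^{(i)}_j-y_j)\pmod q$. Both
assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\gamma>\log(q/\theta)$. By (\ref{eq:vol}) we can fix $h$, and then $\eta$, so
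that $\Vol(T)\ge2^{-\gamma h}$. Implied constants below may depend on these
choices. Let $d=h\ell$ be the least multiple of $h$ that is at least
$\sqrt{2L/\gamma}$, and put $\delta=n^{-1/d}/h$. For large $n$ we have
$\delta^2\le\eta^2/2$.

On $T^\ell\subseteq\T^d$, the sum of the values of $\Phi$ on the $\ell$ blocks is
$O(\ell)$. So there is a half-open interval of length $\delta^2/q$ such that the
set $\cA\subseteq T^\ell$ on which this sum lies in the interval satisfies
$$\Vol(\cA) ~=~ \Omega\bigl(2^{-\gamma d}\,n^{-2/d}/\ell\bigr)
 ~=~ 2^{-(2\sqrt{2\gamma}+o(1))\sqrt L}.$$
For a random $\alpha\in\T^d$ and a non-zero integer $w$, the probability that
$w\alpha\in E_\delta^\ell$ is at most $(h\delta)^d=1/n$. Fix $\alpha$ such that
this happens for no $w$ with $1\le w<n$. By averaging, there is $\zeta\in\T^d$ for
which the set
$$S ~=~ \{w\in\{1,\ldots,n\} : w\alpha+\zeta\in\cA\}$$
has at least $n\Vol(\cA)$ elements.

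Let $w_1,\ldots,w_k,w\in S$ satisfy $\sum_ia_iw_i=qw$. Their images in $\cA$
satisfy the same equation in every block. By the choice of $\cA$, the $\ell$
corresponding values of $\Delta$ add up to less than $\delta^2$. By
Lemma~\ref{lm:potential} each of them is non-negative, hence less than $\delta^2$,
and therefore $(w_i-w)\alpha\in E_\delta^\ell$ for all $i$. The choice of $\alpha$
forces $w_i=w$. Thus $S$ is $\ba$-progression-free, and the theorem follows on
letting $\gamma$ tend to $\log(q/\theta)$.
\end{proof}

\section{The Volume of the Block}\label{sec:volume}

Here we prove (\ref{eq:vol}) and the bounds on $\theta$. Equation (\ref{eq:theta})
says that $\theta$ is the larger fixed point of the function
$$\psi(z) ~=~ 1+\mu-\frac25\rho^2-\frac{5\rho\mu}{8z},$$
which is increasing for $z>0$. Since $\rho\le1/2$,
$$\psi(1)-1 ~=~ \mu\Bigl(1-\frac25\rho(1+\rho)-\frac58\rho\Bigr)
 ~\ge~ \frac{31}{80}\,\mu ~>~ \frac\rho4 .$$
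So the quadratic in (\ref{eq:theta}) is negative at $1$, its roots are real, and
$\theta>1$. It follows that $1+\rho/4<\psi(1)<\psi(\theta)=\theta<1+\rho$.

Define positive non-decreasing functions on $[0,1]$ by $f_0=1$ and
$$f_{j+1}(p) ~=~ \int_0^{\min\{b(p),\,1+\rho\}}f_j(\varphi(u))\,du .$$
Note that $b(0)\ge7/12>\mu$ and $b(1)>1+\rho$. By the first inequality, the last
digit in (\ref{eq:block}) ranges freely over $[0,\mu)$. By the second, the
condition $u_1<b(1)$ is no restriction on the first digit. Integrating over the
digits from last to first, we obtain
$$\lim_{\eta\to0}\Vol(T) ~=~ \mu f_{h-1}(1)/q^h .$$
Thus (\ref{eq:vol}) is a consequence of the following lemma.

\begin{lemma}\label{lm:growth}
The ratio $\theta_j=f_{j+1}(1)/f_j(1)$ is at least $\theta$ for every $j\ge0$.
\end{lemma}
\begin{proof}
We have $\theta_0=1+\rho>\theta$. As $\psi$ is increasing, it is enough to prove
that $\theta_{j+1}\ge\psi(\theta_j)$.

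Put $g=f_j/f_j(1)$ and $I=\int_0^1g$. The function $g$ is non-decreasing and at
most $1$, so $\int_0^zg\le zI$ for $0\le z\le1$. Also $\theta_j=(1+\rho)I$.
Consider the deficit
$$D(p) ~=~ \theta_j-\frac{f_{j+1}(p)}{f_j(1)}
 ~=~ \int_{\min\{b(p),\,1+\rho\}}^{1+\rho}g(\varphi(u))\,du .$$
For $0\le p\le\mu$ we have $b(p)\le1$, and so $D(p)\le\frac54(\mu-p)+\rho I$. For
$\mu\le p\le\mu+\frac45\rho$,
$$D(p) ~=~ \rho\int_0^{1-5(p-\mu)/(4\rho)}g
 ~\le~ \rho I\Bigl(1-\frac{5(p-\mu)}{4\rho}\Bigr).$$
For larger $p$ the deficit vanishes. Hence
$$\int_0^1D ~\le~ \frac58\mu^2+\rho\mu I+\frac25\rho^2I .$$
Using $(1+\rho)I=\theta_j$ and $(1+\rho)\mu=\rho$, we conclude that
$$\theta_{j+1} ~=~ (1+\rho)\Bigl(1-\frac1{\theta_j}\int_0^1D\Bigr)
 ~\ge~ 1+\rho-\frac{5\rho\mu}{8\theta_j}-\rho\mu-\frac25\rho^2 ~=~ \psi(\theta_j),$$
as required.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that sets of size $n^{1-o(1)}$ exist uniformly for all positive
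weights of a given length, and that Behrend's constant can be improved for every
fixed choice of weights.

We have not reached the natural final statement, namely
$\nu_\ba(n)\ge n\,2^{-c_k\sqrt{\log n}}$ with $c_k$ independent of the weights.
For $k=2$ it holds when $q$ is bounded and, by Theorem~\ref{thm:two}, when
$\log q\ge\sqrt{\log n}$. In between, the bounds of Section~\ref{sec:behrend} and
Theorem~\ref{thm:two} meet when $\log q$ has order $(\log n)^{1/3}$, and there
both give the exponent $2/3$. We do not know whether this loss is real.

For ordinary progressions, our improvement concerns only the constant $C$ in
(\ref{eq:shape}), and we have not optimized the estimate of
Section~\ref{sec:volume}. In Theorem~\ref{thm:signs}, the number $\eps$ tends to
zero with $1/Q$ and not with $1/n$, so the theorem does not give $n^{1-o(1)}$ for
any single equation.

\begin{thebibliography}{99}

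\bibitem{B46} F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Nat. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem{E11} M.~Elkin.
An improved construction of progression-free sets.
\emph{Israel J. Math.}, 184:93--128, 2011.

\bibitem{EHPS24} C.~Elsholtz, Z.~Hunter, L.~Proske, and L.~Sauermann.
Improving Behrend's construction: sets without arithmetic progressions in
integers and over finite fields. arXiv:2406.12290, 2024.

\bibitem{ER26} C.~Elsholtz and A.~Roth.
A tower of reducible sets and new lower bounds for three-term progression-free
sets in $\F_p^n$ and in the integers. arXiv:2611.40206, 2026.

\bibitem{ET36} P.~Erd\H{o}s and P.~Tur\'an.
On some sequences of integers.
\emph{J. London Math. Soc.}, 11:261--264, 1936.

\bibitem{GW10} B.~Green and J.~Wolf.
A note on Elkin's improvement of Behrend's construction.
In \emph{Additive Number Theory}, pages 141--144. Springer, 2010.

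\bibitem{KM23} Z.~Kelley and R.~Meka.
Strong bounds for 3-progressions.
In \emph{Proc. 64th IEEE Symposium on Foundations of Computer Science},
pages 933--973, 2023.

\bibitem{Ra26} R.~Raghavan.
Improved bounds for 3-progressions. arXiv:2603.27045, 2026.

\bibitem{R53} K.~F. Roth.
On certain sets of integers.
\emph{J. London Math. Soc.}, 28:104--109, 1953.

\bibitem{Ru93} I.~Z. Ruzsa.
Solving a linear equation in a set of integers I.
\emph{Acta Arith.}, 65:259--282, 1993.

\bibitem{SS42} R.~Salem and D.~C. Spencer.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Nat. Acad. Sci. USA}, 28:561--563, 1942.

\end{thebibliography}

\end{document}
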